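\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\title[Core collapse of the orbit-averaged Landau equation]{Finite time core collapse of the orbit-averaged Landau equation for isolated star clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study H\'enon's orbit-averaged Landau equation
\[
\pa_t F=\pa_q\big(A[F]\,\pa_qF+N[F]\,F\big),
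\]
the standard kinetic model of an isolated isotropic star cluster. It conserves mass and energy, and it differs from the radial homogeneous Landau--Coulomb equation only through the self-consistent gravitational potential. For every bounded nonincreasing datum with a finite moment of order $1/3$, we construct a solution and prove that every maximal solution blows up in finite time. The central phase space density diverges at least like $(T-t)^{-1}$, and $T$ is bounded by the relaxation time multiplied by a logarithm of the shape of the datum. This establishes finite time collapse for this model, which was known from numerical computation and formal analysis. The collapse resembles J.~Chen's mechanism for the perturbed Landau equation, in which blowup is a drift through a scaling family of steady states, normalized by mass and energy.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

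Stellar dynamics predicts that gravitational encounters drive the core of an isolated star cluster to a singularity in finite time. The prediction is called core collapse, or the gravothermal catastrophe, and goes back to H\'enon \cite{Henon}, Antonov \cite{Antonov}, and Lynden-Bell and Wood \cite{LBW}. Decades of computation support it \cite{Cohn,BT}, but to our knowledge it has not been proved for any kinetic model. The cluster is described by
\begin{equation}\label{eq:VPL}
\pa_tf+v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf=\nu\,Q(f,f),\qquad \Delta\phi=4\pi\rho,\qquad \rho=\int_{\R^3} f\,dv,
\end{equation}
where $Q$ is the Landau--Coulomb operator. Encounters are much slower than the orbital motion. The standard model therefore takes $f$ to be, at each time, a spherical isotropic steady state of the Vlasov--Poisson system, and averages $Q$ over the orbits.

Let $\phi$ be the potential of a nonzero, integrable, radial density $\rho\ge0$, and assume that it is bounded. Put $h=\frac12|v|^2+\phi(x)$. The phase volume below the energy $\e<0$ is
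\begin{equation}\label{eq:q}
q_\phi(\e)=|\{h<\e\}|=c_0\int_{\R^3}(\e-\phi)_+^{3/2}\,dx,\qquad c_0=\frac{8\sqrt2\,\pi}{3}.
\end{equation}
Since $|\phi|\gtrsim|x|^{-1}$ at infinity, $q_\phi$ is a convex $C^1$ diffeomorphism of $(\phi(0),0)$ onto $(0,\infty)$. We write $\e(q)$ for its inverse.

A \emph{profile} is a nonzero, nonincreasing, bounded, integrable function $F:(0,\infty)\to[0,\infty)$. A \emph{steady state} with profile $F$ is a function
\begin{equation}\label{eq:steady}
f=F(q_\phi(h))\ \text{ on }\{h<0\},\qquad f=0\ \text{ on }\{h\ge0\},
\end{equation}
such that $\phi$ is the potential of $\int f\,dv$. Each profile has exactly one steady state (Proposition \ref{prop:steady}), so $F$ determines $\e(q)$. In suitable time units, H\'enon's equation \cite{Henon,Cohn} is
\begin{equation}\label{eq:H}
\begin{aligned}
&\pa_tF=\pa_q\big(A\,\pa_qF+NF\big),\qquad N(q)=\int_0^qF,\qquad A(q)=\frac{a(q)}{\e'(q)},\\
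&a(q)=\int_0^\infty\min(q,q_*)F(q_*)\,\e'(q_*)\,dq_* .
\end{aligned}
\end{equation}

If $\e(q)$ is replaced by $q^{2/3}$, then \eqref{eq:H} becomes the radial homogeneous Landau--Coulomb equation in the variable $q=\frac{4\pi}3|v|^3$. In both equations a nonlocal diffusion competes with the reaction $F^2$ contained in $\pa_q(NF)$, and the two terms scale in the same way. Guillen and Silvestre \cite{GS} proved that the homogeneous equation is globally regular. Chen \cite{Chen} proved that it blows up from suitable data once the reaction is multiplied by a constant slightly larger than $1$, a change that destroys the conservation laws. In \eqref{eq:H} the reaction is unchanged, mass and energy are conserved, and the entropy increases. We show that self-gravity alone causes blowup, and that it does so for all data in the class below.

We write $M=\int F$ for the mass, $L=\|F\|_{L^\infty}=\|f\|_{L^\infty}$ for the central phase space density, and $K$ for the kinetic energy of the steady state. By the virial theorem the total energy is $-K$.

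\begin{defn}\label{def:sol}
A \emph{solution} on $[0,T)$ is a curve of profiles $F\in C([0,T);L^1)$ that satisfies \eqref{eq:H} in distributions, with $L(t)$ locally bounded and $\pa_qF\in L^2_{loc}([0,T)\times(0,\infty))$. It is \emph{maximal} if it cannot be extended to a longer interval.
\end{defn}

No boundary condition is imposed, since the flux vanishes automatically at both ends. The main theorem reads as follows.

\begin{thm}\label{thm:blowup}
Let $F_0$ be a profile with $\int q^{1/3}F_0\,dq<\infty$, and let $t_r=M^{7/2}K^{-3/2}$ be its relaxation time. There is a maximal solution of \eqref{eq:H} with datum $F_0$. Every maximal solution conserves mass and energy, and its lifespan $T$ satisfies
\begin{equation}\label{eq:Tstar}
T\le T_*:=C\,t_r\log\Big(2+t_r\|F_0\|_{L^\infty}+\frac1M\int_0^\infty\Big(\frac{q}{Mt_r}\Big)^{1/3}F_0\,dq\Big),
\end{equation}
where $C$ is an absolute constant. Moreover,
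\begin{equation}\label{eq:rate}
\|f(t)\|_{L^\infty}=F(t,0^+)\ge\frac1{T-t}\qquad\text{for all }0\le t<T.
\end{equation}
\end{thm}

The theorem has no smallness or largeness condition, and it covers the Plummer and King models used in computations. Since $F\le M/q$, the singularity forms at $q=0$, the bottom of the potential well.

The next result shows that the growth of $F$ cannot be stopped without making the spatial density large. Given $\Lambda\ge\|F_0\|_{L^\infty}$, solve \eqref{eq:H} on consecutive intervals of length $1/(2\Lambda)$, and at the end of each interval replace $N$ by $\min(N,\Lambda q)$. This levels the top of $F$ at height $\Lambda$, and does nothing if $F\le\Lambda$. We call the result a \emph{capped evolution}. It exists for all time by Proposition \ref{prop:local}.

\begin{thm}\label{thm:density}
Let $F_0$ be as in Theorem \ref{thm:blowup}. There is $c(F_0)>0$ such that, for every $\Lambda\ge\|F_0\|_{L^\infty}$, the central density of any capped evolution satisfies
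\[
\sup_{0\le t\le T_*}\rho(t,0)\ge c(F_0)\,\Lambda^{4/7}.
\]
The supremum includes the values just before each replacement.
\end{thm}

Both theorems rest on a coercive estimate for the entropy production
\begin{equation}\label{eq:D}
D(F)=\int_0^\infty A\,\frac{(\pa_qF)^2}{F}\,dq-\int_0^\infty F^2\,dq ,
\end{equation}
where the first integrand is taken to be zero on $\{F=0\}$.

\begin{thm}\label{thm:coer}
There is an absolute constant $c_*>0$ such that every locally absolutely continuous profile satisfies
\begin{equation}\label{eq:coer}
D(F)\ge c_*K^{3/2}M^{-5/2}.
\end{equation}
\end{thm}

For the homogeneous Landau equation the entropy production vanishes at the Maxwellians. Estimate \eqref{eq:coer} says that a self-gravitating cluster stays a fixed distance from thermal equilibrium, however its mass is distributed over scales.

\begin{remark}
We do not prove uniqueness of solutions, or identify the blowup profile. We prove that $\|f\|_{L^\infty}$ diverges at $T$, but not that the spatial density of the uncapped solution diverges at the same time; Theorem \ref{thm:density} is what we can say about $\rho$. Our results concern \eqref{eq:H}, and blowup for the unaveraged system \eqref{eq:VPL} is not addressed. The constant in \eqref{eq:Tstar} is far from optimal.
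\end{remark}

\subsection{Related works and discussion of the model}

\subsubsection{Core collapse}
Ambartsumian \cite{Amb} and Spitzer \cite{Spitzer} observed that a cluster cannot be Maxwellian, because its mean square escape speed is only four times its mean square speed. Antonov \cite{Antonov} and Lynden-Bell and Wood \cite{LBW} showed that a confined self-gravitating gas may have no entropy maximum. Cohn \cite{Cohn} integrated \eqref{eq:H} numerically from the Plummer model. He found collapse after about $16$ half-mass relaxation times, with a density cusp close to $|x|^{-2.23}$. Self-similar solutions were computed in \cite{LBE} for a gas model and in \cite{HS} for \eqref{eq:H}. Collapse has also been studied for Smoluchowski--Poisson models with a spatially uniform temperature \cite{CRS}. We know of no earlier existence theorem or blowup theorem for \eqref{eq:H}.

\subsubsection{The collisionless problem}
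For $\nu=0$, the system \eqref{eq:VPL} is globally well-posed \cite{Pfaff}, and steady states that decrease with the energy are orbitally stable \cite{LMR}. The blowup in Theorem \ref{thm:blowup} therefore needs both gravity and collisions. The description of steady states as energy minimizers among rearrangements is due to \cite{WZS,Aly,LMR}. Our uniqueness proof is a version of McCann's displacement convexity \cite{McCann}, with the reciprocal of the radius as the coordinate.

\subsubsection{Singularities in kinetic equations}
Finite time singularities have recently been constructed for the inhomogeneous Landau equation \cite{BCGJVY} and the cutoff Boltzmann equation \cite{JSWZZ}, with very hard potentials $\gamma\in(\sqrt3,2]$. They are built on imploding solutions of the compressible Euler equations. Obstructions to this approach for smaller $\gamma$, including the Coulomb case, are given in \cite{GHS}. Singular homoenergetic solutions, which have infinite mass, appear in \cite{CGN}. Entropy production was used to prove blowup for bosons by Escobedo and Vel\'azquez \cite{EV}. For the homogeneous Landau equation, the mass function $N$ was used by Gualdani and Guillen \cite{GG}.

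\subsection{Ideas of the proof}

\subsubsection{Drift through steady states}
The mechanism resembles that of Chen \cite{Chen}. There, the solution stays near a family of steady states that is invariant under a two-parameter scaling group. Mass and energy fix the two parameters. The perturbation then produces a drift along the group whose rate has a definite sign, uniformly in time, and the sign is enough for blowup. The tails are estimated with polynomial weights.

Equation \eqref{eq:H} has this structure, with Vlasov--Poisson steady states in place of Maxwellians and with the collisions as the perturbation. It also has a two-parameter scaling group, and we normalize by mass and energy in the same way. The family of steady states is now infinite dimensional, and we have no approximate profile to linearize around. Where \cite{Chen} uses a stability analysis, we use Theorem \ref{thm:coer}, which gives the sign of the drift on the whole family. A dilation of $q$ by $\lambda$ shifts the entropy by $M\log\lambda$. Hence \eqref{eq:coer} forces the size $\lambda(t)$ of a solution to grow exponentially. An estimate with a polynomial weight shows that $\lambda(t)$ grows at most like $t^3$. The solution must therefore cease to exist.

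\subsubsection{The coercive estimate}
At each point $x$ the velocities are confined to the ball $|v|^2<2|\phi(x)|$. On this ball we compare $D$ with a relative Fisher information, as Desvillettes and Villani \cite{DV} did for the homogeneous equation. The resulting bound carries the factor $\exp(-|\phi|/\theta)$, where $\theta$ is the local temperature. By the virial theorem, the average of $|\phi|/\theta$ with respect to the pressure is exactly $6$. Jensen's inequality then turns the observation of Ambartsumian and Spitzer into \eqref{eq:coer}.

\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:steady} treats the steady states, the coefficient $A$, and the normalization. Theorem \ref{thm:coer} is proved in Section \ref{sec:coer}. Section \ref{sec:est} contains the estimates for solutions, and Section \ref{sec:blowup} the proofs of Theorems \ref{thm:blowup} and \ref{thm:density}. Local solutions are constructed in the Appendix.

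\section{The steady states and the normalization conditions}\label{sec:steady}

\noindent\textbf{Notations.}
The letters $c,C$ denote positive constants. They are absolute unless a dependence is stated. Let $g\ge0$ on $\R^6$ be invariant under simultaneous rotations of $x$ and $v$. Let $m_g(r)$ be its mass in $\{|x|<r\}$, and set
\[
\phi_g(r)=-\int_r^\infty\frac{m_g(s)}{s^2}\,ds,\qquad K(g)=\frac12\iint|v|^2g,\qquad W(g)=-\frac12\int_0^\infty\frac{m_g(r)^2}{r^2}\,dr .
\]
We put $h_g=\frac12|v|^2+\phi_g$ and $\cH=K+W$. Note that $2W(g)=\iint\phi_g\,g$. Expanding the square gives
\begin{equation}\label{eq:expand}
\cH(\tilde g)=\cH(g)+\iint h_g(\tilde g-g)-\frac12\int_0^\infty\frac{(m_{\tilde g}-m_g)^2}{r^2}\,dr .
\end{equation}

\subsection{The steady state of a profile}

Let $\cC_F$ be the set of functions $g$ as above with $K(g)<\infty$ and $\int_Eg\le N(|E|)$ for all measurable $E\subset\R^6$. Such functions satisfy $g\le L$ and $\iint g\le M$. The map $q_\phi\circ h$ pushes Lebesgue measure on $\{h<0\}$ to Lebesgue measure on $(0,\infty)$. Hence the function \eqref{eq:steady} lies in $\cC_F$ for every $\phi$ as in \eqref{eq:q}.

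\begin{prop}\label{prop:steady}
Each profile $F$ has exactly one steady state $f$. It minimizes $\cH$ on $\cC_F$, and its density is radially nonincreasing. Its energy $H(F):=\cH(f)$ satisfies
\begin{equation}\label{eq:virial}
H(F)=-K=\tfrac12W<0,\qquad K\le CM^{7/3}L^{2/3},\qquad \|\phi\|_{L^\infty}+\|\rho\|_{L^\infty}\le C(L,M),
\end{equation}
where $C(L,M)$ is increasing in both arguments. For any two profiles,
\begin{equation}\label{eq:var}
\int\e_2\,(F_2-F_1)\,dq\le H(F_2)-H(F_1)\le\int\e_1\,(F_2-F_1)\,dq .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: existence.}
For $g\in\cC_F$ and $V>0$ we have $m_g(r)\le CLr^3V^3+2K(g)V^{-2}$. Optimizing in $V$ gives
\begin{equation}\label{eq:mbound}
m_g(r)\le\min\big(M,\,CL^{2/5}K(g)^{3/5}r^{6/5}\big),\qquad |W(g)|\le CM^{7/6}L^{1/3}K(g)^{1/2}.
\end{equation}
Thus $\phi_g$ is bounded, $\cH$ is bounded below, and $K$ is bounded along a minimizing sequence. A subsequence converges weakly-$*$ in $L^\infty$ to some $g\in\cC_F$. The functions $m(r)$ converge pointwise, because the mass in $\{|v|>V\}$ is at most $2KV^{-2}$. By \eqref{eq:mbound} and dominated convergence $W$ converges, while $K$ is lower semicontinuous. So $g$ is a minimizer.

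The set $\cC_F$ is invariant under the map $\tilde g\mapsto\tilde g(x/\ell,\ell v)$, which changes the energy to $\ell^{-2}K+\ell^{-1}W$. Taking $\ell$ large shows that the minimum is negative, so $g\neq0$. Differentiating at $\ell=1$ shows that $2K+W=0$ at every minimizer.

Let $f$ be given by \eqref{eq:steady} with $\phi=\phi_g$. Then
\[
\iint h_g\,g\ge-\int_{\phi(0)}^0\Big(\int_{\{h_g<\e\}}g\Big)d\e\ge-\int_{\phi(0)}^0N(q_\phi(\e))\,d\e=\iint h_g\,f .
\]
By \eqref{eq:expand} and minimality, $m_f=m_g$ and $f$ is also a minimizer. Hence $f$ is a steady state. The bounds in \eqref{eq:virial} follow from \eqref{eq:mbound} and $\rho\le c_0L|\phi(0)|^{3/2}$.

For the upper bound in \eqref{eq:var}, apply \eqref{eq:expand} with $g=f_1$ and $\tilde g=F_2(q_{\phi_1}(h_1))\in\cC_{F_2}$. The lower bound follows by exchanging the indices.

\textbf{Step 2: the layers of a steady state.}
Let $f$ be any steady state with profile $F$. For $0<s<L$ put $q_s=|\{F>s\}|$ and $\e_s=\e(q_s)$. Up to a null set, $\{f>s\}=\{h<\e_s\}$. The spatial density of this set is $\rho_s=c_0(\e_s-\phi)_+^{3/2}$, and $\int\rho_s\,dx=q_s$. With $\kappa=\frac35c_0^{-2/3}$,
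\[
\rho=\int_0^L\rho_s\,ds,\qquad K=\kappa\int_0^L\!\!\int\rho_s^{5/3}\,dx\,ds .
\]
In particular $\rho$ is radially nonincreasing. At each $x$, the number $\rho_s(x)$ minimizes $\kappa z^{5/3}+(\phi(x)-\e_s)z$ over $z\ge0$. Therefore
\begin{equation}\label{eq:layer}
\int\big(\kappa\tilde\rho^{5/3}+\phi\tilde\rho\big)dx\ge\int\big(\kappa\rho_s^{5/3}+\phi\rho_s\big)dx\qquad\text{whenever }\tilde\rho\ge0,\ \int\tilde\rho\,dx=q_s .
\end{equation}

For $0<\mu<q_s$, let $1/y(s,\mu)$ be the radius of the ball that contains $\rho_s$-mass $\mu$. Then $y$ is $C^1$ in $\mu$, $\pa_\mu y<0$, and $\rho_s=y^4/(4\pi|\pa_\mu y|)$ at radius $1/y$. Let $\varpi$ be the measure $ds\,d\mu$ on $\{0<\mu<q_s\}$. It has mass $M$, and $\int y\,d\varpi=|\phi(0)|$. By Newton's theorem the energy equals
\begin{equation}\label{eq:Ey}
\cE[y]=\frac{\kappa}{(4\pi)^{2/3}}\int y^{8/3}|\pa_\mu y|^{-2/3}\,d\varpi-\frac12\iint\min(y,y_*)\,d\varpi\,d\varpi_* .
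\end{equation}
The function $y^{8/3}z^{-2/3}$ is strictly convex on $(0,\infty)^2$, and $-\min(y,y_*)$ is convex. So $\cE$ is strictly convex on functions $y>0$ with $\pa_\mu y<0$.

\textbf{Step 3: uniqueness.}
Let $y^0,y^1$ come from two steady states with profile $F$, and put $y^\tau=(1-\tau)y^0+\tau y^1$. This function defines radial layers $\rho_s^\tau$ of mass $q_s$. Let $n_\tau(\eta)=\varpi\{y^\tau>\eta\}$ be the total mass inside the radius $1/\eta$. The last term of \eqref{eq:Ey} is $-\frac12\int n_\tau^2\,d\eta$, and $\iint\phi^0\rho_s^\tau\,dx\,ds=-\int n_0n_\tau\,d\eta$. By \eqref{eq:layer},
\[
\cE[y^\tau]-\cE[y^0]\ge-\frac12\int_0^\infty(n_\tau-n_0)^2\,d\eta\ge-\frac\tau2\,\|n_\tau-n_0\|_{L^\infty}\int|y^1-y^0|\,d\varpi .
\]
The functions $n_\tau$ are monotone and $n_0$ is continuous, so the pointwise convergence $y^\tau\to y^0$ gives $\|n_\tau-n_0\|_{L^\infty}\to0$. Thus the convex function $\tau\mapsto\cE[y^\tau]$ has a nonnegative right derivative at $0$. By symmetry it has a nonpositive left derivative at $1$. It is therefore constant, and strict convexity gives $y^0=y^1$.
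\end{proof}

\subsection{Estimates of the diffusion coefficient}

The pressure of a steady state is
\begin{equation}\label{eq:P}
P(x)=\frac13\int|v|^2f\,dv=c_0\int_{\phi(x)}^0(\e-\phi(x))^{3/2}F(q_\phi(\e))\,d\e,\qquad \int P\,dx=\frac23K .
\end{equation}

\begin{lem}\label{lem:coef}
Every profile satisfies, for all $q>0$,
\begin{gather}
q\,\e'(q)\le\e(q)-\phi(0)\le\min\big(|\phi(0)|,\,Cq^{1/3}\rho(0)^{1/2}\big),\label{eq:eprime}\\
N(q)^2A(q)\le CKq^{5/3},\qquad N(q)^4\le Cq^2\rho(0).\label{eq:Abound}
\end{gather}
\end{lem}

\begin{proof}
The first inequality in \eqref{eq:eprime} holds because $\e$ is concave. The second follows from $\e<0$, and from inserting $\phi(r)\le\phi(0)+\frac{2\pi}3\rho(0)r^2$ in \eqref{eq:q}.

Let $R$ be the radius of the ball $\{\phi<\e(q)\}$, and put $m=m_f(R)$. Stars with energy below $\e(q)$ lie in this ball, so $m\ge N(q)$. Since $\rho$ is nonincreasing, $m_f(r)\ge m\,r^3/R^3$ for $r\le R$. Hence $\e(q)-\phi(r)\ge\frac12mR^{-3}(R^2-r^2)$, and \eqref{eq:q} gives
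\[
q\ge c\,(mR)^{3/2}.
\]
It follows that $\rho(0)\ge c\,mR^{-3}\ge c\,m^4q^{-2}$. By H\"older's inequality,
\begin{equation}\label{eq:p}
\frac1{\e'(q)}=\frac32c_0\int_{|x|<R}(\e(q)-\phi)^{1/2}\,dx\le Cq^{1/3}R^2\le Cq^{5/3}N(q)^{-2}.
\end{equation}
Finally, \eqref{eq:q} and \eqref{eq:P} give $a(q)\le\int q_*F(q_*)\e'(q_*)\,dq_*=\int P\,dx=\frac23K$.
\end{proof}

We call a set $\cK$ of profiles \emph{admissible} if it is compact in $L^1$ and bounded in $L^\infty$.

\begin{lem}\label{lem:cont}
On an admissible set $\cK$, the maps $F\mapsto\e'$ and $F\mapsto A$ are continuous from $L^1$ to $C_{loc}(0,\infty)$. Moreover, $A$ is bounded below by a positive constant on each compact subset of $(0,\infty)$, uniformly on $\cK$, and
\begin{equation}\label{eq:Agrowth}
A(q)\le C_\cK\,(q+q^{5/3}).
\end{equation}
\end{lem}

\begin{proof}
Let $F_n\to F$ in $\cK$. The densities $\rho_n$ are monotone and uniformly bounded in $L^1\cap L^\infty$. Along a subsequence they converge a.e.\ to some $\bar\rho$. Then $\phi_n\to\bar\phi$ uniformly, and the potential energies converge. By \eqref{eq:virial} and \eqref{eq:var}, $W_n=2H(F_n)\to2H(F)<0$, so $\bar\rho\ne0$.

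By \eqref{eq:q}, $q_{\phi_n}\to q_{\bar\phi}$ in $C^1_{loc}(-\infty,0)$. The monotone functions $F_n$ converge at each continuity point of $F$. Hence $f_n$ converges a.e.\ to the function \eqref{eq:steady} built from $F$ and $\bar\phi$. The $f_n$ are uniformly bounded with uniformly bounded velocity support, so the limit has density $\bar\rho$. It is thus the steady state of $F$. By uniqueness the whole sequence converges, and $\e_n'\to\e'$ locally uniformly.

In the integral defining $a_n(q)$, the region $q_*<\delta$ contributes at most $C_\cK\delta$. The region $q_*>1/\delta$ contributes at most $C_\cK q\delta$, since $F_n\le M_n/q_*$. So $A_n\to A$ locally uniformly. The lower bound follows from $A>0$ and compactness.

The number $N(1)$ is bounded below on $\cK$, so \eqref{eq:Abound} gives \eqref{eq:Agrowth} for $q\ge1$. For $q\le1$ we use $a(q)\le qL|\phi(0)|$, the inequality $1/\e'(q)\le1/\e'(1)$, and \eqref{eq:p}.
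\end{proof}

\subsection{Scaling and normalization conditions}

If $f$ is a steady state, so is $\ell^2\sigma f(\ell x,\sigma v)$ for all $\ell,\sigma>0$. Its profile is $\alpha F(\lambda q)$, where $\alpha=\ell^2\sigma$ and $\lambda=\ell^3\sigma^3$. Its energy function is a constant multiple of $\e(\lambda q)$, so its diffusion coefficient is $\alpha\lambda^{-2}A(\lambda q)$. Consequently \eqref{eq:H} is invariant under
\begin{equation}\label{eq:scale}
F(t,q)\mapsto\alpha F(\alpha t,\lambda q),\qquad M\mapsto\alpha\lambda^{-1}M,\qquad K\mapsto\alpha^3\lambda^{-7/3}K,
\end{equation}
for all $\alpha,\lambda>0$. As in \cite{Chen}, we fix the two parameters by mass and energy. The choice $\alpha=t_r$, $\lambda=Mt_r$ gives
\begin{equation}\label{eq:normal}
M=K=1 .
\end{equation}
In these variables $T_*=C\log(2+\|F_0\|_{L^\infty}+\int q^{1/3}F_0)$, and $\|F_0\|_{L^\infty}\ge c$ by \eqref{eq:virial}.

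\section{The coercive estimate of the entropy production}\label{sec:coer}

This section proves Theorem \ref{thm:coer}. Put $G=-\pa_qF\ge0$. Integration by parts gives
\begin{equation}\label{eq:G}
\int G=L,\qquad\int qG=M,\qquad\int\min(q,q_*)G(q_*)\,dq_*=N(q),\qquad\int NG=\int F^2 .
\end{equation}

\subsection{Localization in space}

Let $\beta=G/(F\e')$ on $\{F>0\}$. Expanding the square and using \eqref{eq:G}, we find
\[
D(F)=\frac12\iint\min(q,q_*)\,FF_*\,(\beta-\beta_*)^2\,\e'\e'_*\,dq\,dq_* .
\]
We insert \eqref{eq:q} for $\min(q,q_*)$. For fixed $x$, put $\Phi=|\phi(x)|$ and write $\e=-\Phi(1-s)$ with $0<s<1$. Define
\[
u(s)=F\big(q_\phi(-\Phi(1-s))\big),\qquad g=-u'/u\ \text{ on }\{u>0\}.
\]
The function $u$ is bounded, nonincreasing and locally absolutely continuous, and $u(1^-)=0$. We obtain $D=\int\cD(x)\,dx$ with
\begin{equation}\label{eq:Dloc}
\cD(x)=\frac{c_0}2\,\Phi^{3/2}\int_0^1\!\!\int_0^1\min(s,s_*)^{3/2}\,uu_*\,(g-g_*)^2\,ds\,ds_* .
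\end{equation}
In the same variables,
\[
\rho=\frac32c_0\Phi^{3/2}\int_0^1s^{1/2}u\,ds,\qquad P=c_0\Phi^{5/2}I,\qquad I:=\int_0^1s^{3/2}u\,ds .
\]

\subsection{The estimate on the ball of bound velocities}

\begin{lem}\label{lem:local}
Suppose that $P(x)>0$, and let $b=\rho\Phi/P$. Then
\[
\cD(x)\ge\frac{25}{4c_0}\,e^{-b}\,P^2\,\Phi^{-7/2}.
\]
\end{lem}

\begin{proof}
The mean of $g$ with respect to the weight $s^{3/2}u$ is
\[
-\frac1I\int_0^1s^{3/2}u'\,ds=\frac3{2I}\int_0^1s^{1/2}u\,ds=b .
\]
Since $\min(s,s_*)\ge ss_*$ on $(0,1)^2$, formula \eqref{eq:Dloc} gives
\[
\cD(x)\ge c_0\Phi^{3/2}\,I\,X,\qquad X:=\int_0^1s^{3/2}u\,(g-b)^2\,ds .
\]
Put $Z=\int_0^1s^{3/2}ue^{bs}\,ds$, so that $Z\ge I$. Because $u(1^-)=0$,
\[
\int_0^1s^{3/2}u\,(g-b)\,se^{bs}\,ds=-\int_0^1s^{5/2}\,(ue^{bs})'\,ds=\frac52Z .
\]
The Cauchy--Schwarz inequality gives
\[
\frac{25}4Z^2\le X\int_0^1s^{7/2}ue^{2bs}\,ds\le Xe^bZ .
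\]
Hence $X\ge\frac{25}4e^{-b}I$. It remains to substitute $I=P/(c_0\Phi^{5/2})$.
\end{proof}

\subsection{Integration in space}

The density vanishes wherever $P$ does. By \eqref{eq:virial} and \eqref{eq:P},
\[
\int Pb\,dx=\int\rho\Phi\,dx=2|W|=4K=6\int P\,dx .
\]
Jensen's inequality for the measure $P\,dx$, the Cauchy--Schwarz inequality and Lemma \ref{lem:local} give
\begin{equation}\label{eq:jensen}
\Big(\frac23e^{-3}K\Big)^2\le\Big(\int Pe^{-b/2}\,dx\Big)^2\le\frac{4c_0}{25}\,D(F)\int\Phi^{7/2}\,dx .
\end{equation}

We have $\Phi(r)\le M/r$. We also have $\Phi(r)=\int_r^\infty m_f\,s^{-2}\,ds\le(2|W|/r)^{1/2}=(4K/r)^{1/2}$. Using the second bound for $r<M^2/(4K)$ and the first for larger $r$, we get
\[
\int\Phi^{7/2}\,dx\le CM^{5/2}K^{1/2}.
\]
Together with \eqref{eq:jensen}, this proves Theorem \ref{thm:coer}.\qed

\section{Conservation laws and weighted estimates}\label{sec:est}

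Let $F$ be a solution on $[0,T)$, and denote its flux by $J=NF-AG$. For $T_1<T$ the set $\cK=\{F(t):t\le T_1\}$ is admissible. By \eqref{eq:Agrowth}, \eqref{eq:G} and $N\le Lq$,
\begin{equation}\label{eq:flux}
\int_0^\infty\frac{|J(t,q)|}{q}\,dq\le C_\cK\qquad\text{for a.e. }t\le T_1 .
\end{equation}
Choose cutoffs $\zeta_n\in C_c^\infty(0,\infty)$ that increase to $1$, equal $1$ on $[1/n,n]$, and satisfy $|\zeta_n'|\le C/q$. Then $\int_0^{T_1}\!\int|\zeta_n'||J|\to0$ by \eqref{eq:flux}. Hence
\begin{equation}\label{eq:weak}
\int\psi\,(F(t_2)-F(t_1))\,dq=-\int_{t_1}^{t_2}\!\!\int\psi'J\,dq\,dt
\end{equation}
for all $\psi\in C^1(0,\infty)$ such that $\psi$ and $q\psi'$ are bounded. Taking $\psi(q)=\int_q^\infty\chi$ with $\chi\in C_c(0,\infty)$, we see that for a.e.\ $q$ the function $N(\cdot,q)$ is absolutely continuous, with
\begin{equation}\label{eq:Neq}
\pa_tN=J=NF-AG .
\end{equation}

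\subsection{Mass and energy}

\begin{lem}\label{lem:cons}
The quantities $M$ and $K$ are constant in time.
\end{lem}

\begin{proof}
For the mass, take $\psi=1$ in \eqref{eq:weak}. For the energy, let $\e_t$ be the energy function of $F(t)$. By \eqref{eq:G}, for a.e.\ $t$,
\begin{equation}\label{eq:orth}
\int\e_t'\,J(t)\,dq=\int NF\e_t'\,dq-\int aG\,dq=0 .
\end{equation}
By \eqref{eq:eprime}, each $\e_t$ is allowed as a test function in \eqref{eq:weak}. Take a partition of $[0,t]$, and let $\pi(\tau)$ be the left endpoint of the interval containing $\tau$. Summing the upper bound in \eqref{eq:var} over the partition gives
\[
H(F(t))-H(F_0)\le-\int_0^t\!\!\int\e'_{\pi(\tau)}(q)\,J(\tau,q)\,dq\,d\tau .
\]
As the mesh tends to zero, $\e'_{\pi(\tau)}\to\e'_\tau$ pointwise by Lemma \ref{lem:cont}. The integrand is dominated by $C_\cK|J|/q$. So the right side tends to $0$, by \eqref{eq:flux} and \eqref{eq:orth}. Using right endpoints and the lower bound in \eqref{eq:var} gives the opposite inequality.
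\end{proof}

\subsection{The supremum and a polynomial weight}

Define
\[
Y(F)=\int_0^\infty(M^3-N^3)\,q^{-2/3}\,dq .
\]
We have $M^2(M-N)\le M^3-N^3\le3M^2(M-N)$ and $\int(M-N)q^{-2/3}\,dq=3\int q^{1/3}F\,dq$. Therefore
\begin{equation}\label{eq:Yequiv}
3M^2\int q^{1/3}F\,dq\le Y(F)\le9M^2\int q^{1/3}F\,dq .
\end{equation}
The cube in $Y$ is chosen to cancel the factor $N^{-2}$ in the bound \eqref{eq:Abound} for $A$.

\begin{lem}\label{lem:Y}
There is an absolute constant $C_1$ such that, for $0\le t_1\le t<T$,
\begin{gather}
Y(F(t))\le Y(F(t_1))+C_1KM(t-t_1),\label{eq:Y}\\
L(t)\le\frac{L(t_1)}{1-L(t_1)(t-t_1)}\qquad\text{if }L(t_1)(t-t_1)<1.\label{eq:riccati}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{eq:Neq} and \eqref{eq:Abound},
\[
\pa_t(M^3-N^3)\le3N^2AG\le C_1Kq^{5/3}G .
\]
We integrate in time, multiply by $q^{-2/3}$, and integrate in $q$. Since $\int qG=M$, this gives \eqref{eq:Y}.

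Next, \eqref{eq:Neq} gives $\pa_tN\le NF\le L^2q$. Since $L=\sup_qN/q$, we obtain $L(t)\le L(t_1)+\int_{t_1}^tL^2$. Comparison with the equation $\dot L=L^2$ proves \eqref{eq:riccati}.
\end{proof}

\subsection{The entropy}

Let $S(F)=-\int F\log F\,dq$. Suppose that $M=1$, and define the \emph{size} $\lambda=\lambda(F)$ by the condition that $\lambda F(\lambda q)$ have unit moment of order $1/3$. That is,
\[
\lambda^{1/3}=\int q^{1/3}F\,dq .
\]
We apply Gibbs' inequality with the probability density $(6\lambda)^{-1}\exp(-(q/\lambda)^{1/3})$, and obtain
\begin{equation}\label{eq:gibbs}
-\log L\le S(F)\le1+\log(6\lambda).
\end{equation}
In particular, by scaling, every profile with $Y(F)<\infty$ has finite entropy.

\begin{lem}\label{lem:entropy}
If $Y(F_0)<\infty$, then $S(F(t))=S(F_0)+\int_0^tD(F(\tau))\,d\tau$ for all $t<T$.
\end{lem}

\begin{proof}
For $\delta>0$ put $\eta_\delta(F)=\int_0^F\log(z+\delta)\,dz$. Locally, $F\in L^2_tH^1_q$ and $\pa_tF\in L^2_tH^{-1}_q$, so the chain rule applies to $\int\zeta_n\eta_\delta(F)\,dq$. The term containing $\zeta_n'$ tends to zero by \eqref{eq:flux}, because $\eta_\delta'(F)$ is bounded. Letting $n\to\infty$, we get
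\[
\int\eta_\delta(F(t))\,dq-\int\eta_\delta(F_0)\,dq=-\int_0^t\!\!\int\frac{AG^2}{F+\delta}\,dq\,d\tau+\int_0^t\!\!\int\frac{NFG}{F+\delta}\,dq\,d\tau .
\]
Now let $\delta\downarrow0$ and apply monotone convergence in each term. The left side tends to $S(F_0)-S(F(t))$, which is finite by \eqref{eq:Y}. The last term tends to $\int_0^t\!\int F^2$ by \eqref{eq:G}.
\end{proof}

\section{Finite time blowup}\label{sec:blowup}

We impose the normalization \eqref{eq:normal} on $F_0$. The following local result is proved in the Appendix.

\begin{prop}\label{prop:local}
Let $F_0$ be any profile with $Y(F_0)<\infty$, and put $L_0=\|F_0\|_{L^\infty}$. Then \eqref{eq:H} has a solution with datum $F_0$ on the closed interval $[0,1/(2L_0)]$, and it satisfies $F\le2L_0$.
\end{prop}

\subsection{The drift of the scaling parameter}

The next lemma leaves some room in its hypotheses, so that it also applies to capped evolutions.

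\begin{lem}\label{lem:drift}
Let $t\ge0$, and let $F$ be a profile of mass one such that
\begin{equation}\label{eq:twolaws}
S(F)\ge S(F_0)+\tfrac13c_*t,\qquad Y(F)\le Y(F_0)+1+C_1t .
\end{equation}
If the absolute constant in \eqref{eq:Tstar} is large enough, then $t<T_*$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda(F)$ and $\lambda_0=\lambda(F_0)$. The first inequality and \eqref{eq:gibbs} give
\[
\log\lambda\ge\tfrac13c_*t-1-\log(6L_0).
\]
The second inequality and \eqref{eq:Yequiv} give $\lambda^{1/3}\le3\lambda_0^{1/3}+1+C_1t$. Therefore
\[
\tfrac13c_*t\le1+\log(6L_0)+3\log\big(3\lambda_0^{1/3}+1+C_1t\big).
\]
This implies $t<C\log(2+L_0+\lambda_0^{1/3})$ for an absolute constant $C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:blowup}}

Let $F$ be a solution on $[0,T)$. By Lemma \ref{lem:cons}, $M=K=1$ at all times. For a.e.\ $t$ the profile $F(t)$ is locally absolutely continuous, so $D(F(t))\ge c_*$ by Theorem \ref{thm:coer}. Lemmas \ref{lem:Y} and \ref{lem:entropy} now show that $F(t)$ satisfies \eqref{eq:twolaws} for every $t<T$. Hence $T\le T_*$.

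To construct a maximal solution, put $t_0=0$ and $t_{j+1}=t_j+1/(2L(t_j))$, and apply Proposition \ref{prop:local} on each interval $[t_j,t_{j+1}]$. The hypothesis $Y<\infty$ persists by \eqref{eq:Y}. The concatenation is a solution, so $t_j$ increases to some $T\le T_*$. Then $L(t_j)\to\infty$, and the solution is maximal.

Finally, let $F$ be any maximal solution, and suppose that $L(t_1)(T-t_1)<1$ for some $t_1<T$. By \eqref{eq:riccati}, $L$ is bounded on $[0,T)$. By \eqref{eq:Y} and Helly's theorem, the profiles $F(t)$, $t<T$, lie in one admissible set $\cK$ on which $Y$ is bounded. So \eqref{eq:flux} holds uniformly up to $T$. By \eqref{eq:Neq}, $N(t)$ has a limit as $t\to T$. By compactness, $F(t)$ converges in $L^1$ to a profile $F(T)\in\cK$.

The entropy and $\int F^2$ are bounded on $\cK$, so Lemma \ref{lem:entropy} gives $\int_0^T\!\int AG^2/F<\infty$. With the lower bound for $A$ in Lemma \ref{lem:cont}, this shows that $G\in L^2_{loc}([0,T]\times(0,\infty))$. Proposition \ref{prop:local} with datum $F(T)$ then extends the solution, which contradicts maximality. This proves \eqref{eq:rate}.\qed

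\subsection{Proof of Theorem \ref{thm:density}}

Suppose that the central density is at most $\varrho=\delta\Lambda^{4/7}$ on $[0,T_*]$. We derive a contradiction when $\delta$ is small in terms of $T_*$ alone.

Consider a replacement that changes a profile $F$ into $\hat F\neq F$. There is a unique $\bar q>0$ with $N(\bar q)=\Lambda\bar q$. We have $\hat F=\Lambda$ on $(0,\bar q)$ and $\hat F=F$ on $(\bar q,\infty)$. The mass is unchanged, and the entropy does not decrease, by Jensen's inequality. The second bound in \eqref{eq:Abound} gives
\[
\bar q\le C\varrho^{1/2}\Lambda^{-2}.
\]
Since $\cC_{\hat F}\subset\cC_F$, we have $H(\hat F)\ge H(F)$. In the other direction, \eqref{eq:var} and \eqref{eq:eprime} give
\[
H(\hat F)-H(F)\le\int_0^{\bar q}\big(\e-\phi(0)\big)(\hat F-F)\,dq\le C\Lambda\bar q^{\,4/3}\varrho^{1/2}\le C\varrho^{7/6}\Lambda^{-5/3}.
\]
Similarly,
\[
Y(\hat F)-Y(F)\le(\Lambda\bar q)^3\int_0^{\bar q}q^{-2/3}\,dq\le C\varrho^{5/3}\Lambda^{-11/3}.
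\]

There are at most $2\Lambda T_*$ replacements in $[0,T_*]$, and $\Lambda\ge L_0\ge c$. Together they decrease $K$ by at most $C\delta^{7/6}T_*$. They increase $Y$ by at most $C\delta^{5/3}\Lambda^{-12/7}T_*\le C\delta^{5/3}T_*$. Choose $\delta$ so that both amounts are at most $\frac12$.

Between replacements, Lemmas \ref{lem:cons}, \ref{lem:Y} and \ref{lem:entropy} apply. Thus $\frac12\le K\le1$ on $[0,T_*]$, and $D\ge2^{-3/2}c_*>\frac13c_*$ for a.e.\ $t$. The profile at time $t=T_*$ then satisfies \eqref{eq:twolaws}, which contradicts Lemma \ref{lem:drift}.\qed

\appendix

\section{Construction of local solutions}

We prove Proposition \ref{prop:local} by a splitting scheme for \eqref{eq:Neq}. The constants here may depend on $F_0$, but not on the time step $\tau$. We take $\tau=1/(2L_0n)$ for a large integer $n$, and perform $n$ steps.

\subsection{The scheme}

Start from $F^0=F_0$. Given a profile $F^k$ of mass $M$, let $N^k$, $A^k$ and $L_k$ be the associated quantities, and set
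\[
\tilde N^k(q)=N^k\big(q+\tau N^k(q)\big).
\]
This function is concave and nondecreasing. It tends to $M$ at infinity, and $\tilde N^k\le L_k(1+\tau L_k)q$.

The coefficient $A^k$ is continuous and positive on $I_\tau=[\tau,1/\tau]$. So there is a unique $w\in C^2(I_\tau)$ with
\[
w-\tau A^kw''=\tilde N^k\ \text{ in }I_\tau,\qquad w=\tilde N^k\ \text{ on }\pa I_\tau .
\]
On a component of $\{w>\tilde N^k\}$, the function $w-\tilde N^k$ would be convex and would vanish at both ends, which is impossible. Hence $w\le\tilde N^k$ and $w''\le0$.

Define $N^{k+1}=w$ on $I_\tau$ and $N^{k+1}=\tilde N^k$ elsewhere. Since $w\le\tilde N^k$, the slope does not increase at either junction, so $N^{k+1}$ is concave. It vanishes at $0$ and tends to $M$. Therefore $F^{k+1}=\pa_qN^{k+1}$ is a profile of mass $M$, and $L_{k+1}\le L_k(1+\tau L_k)$. This gives $1/L_{k+1}\ge1/L_k-\tau$, so $L_k\le2L_0$ for $k\le n$.

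Put $G^{k+1}=-w''\mathbf 1_{I_\tau}\ge0$. The scheme can be written as
\begin{equation}\label{eq:scheme}
N^{k+1}-N^k=\tau\,(R^k-A^kG^{k+1}),\qquad R^k(q)=N^k(q)\int_0^1F^k\big(q+\sigma\tau N^k(q)\big)\,d\sigma .
\end{equation}
We have $\int G^{k+1}\le2L_0$ and $\int qG^{k+1}\le M$. Since $F^k$ is monotone, $0\le R^k\le N^kF^k$ and $\|N^kF^k-R^k\|_{L^1}\le C\tau$.

\subsection{Uniform bounds}

By convexity of the cube, \eqref{eq:scheme}, \eqref{eq:Abound} and \eqref{eq:virial},
\[
(N^k)^3-(N^{k+1})^3\le3\tau(N^k)^2A^kG^{k+1}\le C\tau q^{5/3}G^{k+1}.
\]
Thus $Y(F^{k+1})\le Y(F^k)+C\tau$. All the $F^k$ lie in the set $\cK$ of profiles with mass $M$, $L\le2L_0$ and $Y\le C$. This set is admissible, by Helly's theorem and \eqref{eq:Yequiv}.

From \eqref{eq:Agrowth} and \eqref{eq:scheme} we get
\begin{equation}\label{eq:lip}
d(F^{k+1},F^k)\le C\tau,\qquad\text{where }\ d(F,\tilde F):=\int_0^\infty|N-\tilde N|\,\frac{dq}q .
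\end{equation}
On $\cK$ we have $|N-\tilde N|\le C\min(q,q^{-1/3})$. So the metric $d$ is continuous for the $L^1$ topology, and by compactness it induces that topology on $\cK$.

Let $0\le\zeta\in C_c^\infty(0,\infty)$, and take $\tau$ so small that $\zeta$ is supported inside $I_\tau$. Integration by parts and \eqref{eq:lip} give
\[
\int\zeta G^{k+1}(N^{k+1}-N^k)\,dq\ge\frac12\int\zeta\big((F^{k+1})^2-(F^k)^2\big)dq-C_\zeta\tau .
\]
By \eqref{eq:scheme}, the left side is at most $C_\zeta\tau-\tau\int\zeta A^k(G^{k+1})^2\,dq$. We sum over $k$ and use the lower bound for $A^k$ from Lemma \ref{lem:cont}. This yields
\begin{equation}\label{eq:L2}
\sum_{k<n}\tau\int\zeta\,(G^{k+1})^2\,dq\le C_\zeta .
\end{equation}

\subsection{Passage to the limit}

By \eqref{eq:lip} and the Arzel\`a--Ascoli theorem, a subsequence of the piecewise constant interpolants converges in $L^1$, uniformly in time, to some $F\in C([0,1/(2L_0)];\cK)$ with $F(0)=F_0$. By Lemma \ref{lem:cont}, the interpolants of $A^k$ converge locally uniformly to the coefficient $A$ of $F$. By \eqref{eq:L2}, those of $G^{k+1}$ converge weakly in $L^2_{loc}([0,1/(2L_0)]\times(0,\infty))$ to $-\pa_qF$. Those of $R^k$ converge in $L^1$ to $NF$.

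Passing to the limit in \eqref{eq:scheme} gives $\pa_tN=A\,\pa_qF+NF$ in distributions. Differentiating in $q$ gives \eqref{eq:H}.\qed

\end{document}
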